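\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=3.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\wh}{\widehat w}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\numberwithin{equation}{section}

\title{Soliton resolution for KdV integrable turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth, statistically stationary solution of the KdV equation with finite moments is, apart from a possible condensate, a gas of solitons. Where the Lyapunov exponent is positive, the Schr\"odinger operator has pure point spectrum, and each eigenfunction travels with the velocity given by El's equation of state. No independence, mixing or low density is assumed. We then show that ergodic initial data relax, in time average, to such states with the same density of states. The data may be any random soliton gas or, in the large volume limit, any random function with bounded derivatives. The skewness and kurtosis converge to functionals of the density of states, which we compute.
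\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the statistical behaviour of non-decaying solutions of the Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
u_t-6uu_x+u_{xxx}=0 .
\end{equation}
The equation says that the linear system
\begin{equation}\label{lax}
L\psi:=-\psi_{xx}+u\psi=z\psi,\qquad \psi_t=(2u+4z)\psi_x-u_x\psi
\end{equation}
is compatible. A multi-soliton solution is a reflectionless potential with eigenvalues $E_j=-\kappa_j^2$. In terms of the normalized eigenfunctions,
\begin{equation}\label{sum}
u(x,t)=-4\sum_j\kappa_j\,\psi_j(x,t)^2 .
\end{equation}
A single soliton has velocity $4\kappa^2$, and its eigenfunction decays at the rate $\kappa$ and satisfies $\int\psi^4dx=\kappa/3$.

Zakharov \cite{Z71} proposed to treat infinitely many solitons as a gas, and El \cite{El03} extended his theory to high density. If $f(d\kappa)$ counts solitons per unit length, their velocities are predicted to obey the equation of state
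\begin{equation}\label{eos}
v(\kappa)=4\kappa^2+\frac1\kappa\int\log\Big|\frac{\kappa+\mu}{\kappa-\mu}\Big|\,\big(v(\kappa)-v(\mu)\big)\,f(d\mu).
\end{equation}
Work on integrable turbulence \cite{Z09,BDE} is guided by three expectations. A random wave field should settle into a statistically stationary state. That state should be a gas of solitons obeying \eqref{eos}. Its statistics should be computable from $f$. The mean and the variance are conserved and known \cite{El16}. The skewness and the kurtosis are not conserved. They were studied numerically in \cite{DP}, and \cite{CE} derives a kurtosis formula for the focusing nonlinear Schr\"odinger equation within soliton gas theory.

The rigorous results begin from particular solutions or ensembles. Girotti, Grava, Jenkins and McLaughlin \cite{GGJM} obtained primitive potentials of \cite{DZZ} as limits of multi-solitons and found their elliptic asymptotics. The passage of a trial soliton through such a gas, for modified KdV, is analysed in \cite{GGJMM}. The papers \cite{Do,BCSR} address the positions and velocities of the solitons within a multi-soliton solution, and \cite{KT,HD} study the macroscopic equations themselves. White noise is known to be invariant \cite{KMV}. For the Toda lattice, Aggarwal \cite{A} established the effective velocities in thermal equilibrium, and Aggarwal and Nicoletti \cite{AN} proved a hydrodynamic limit. To our knowledge, there has been no description of a general stationary state of \eqref{kdv}. Such a description is needed for the initial value problem, where one knows little about the limit beyond its stationarity.

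\subsection{Stationary states}\label{sec:def}

A random smooth real solution of \eqref{kdv} on $\R^2$ is \emph{admissible} if its law is invariant under translations in $x$ and
\begin{equation}\label{mom}
\sup_t\E|\partial_x^ku(0,t)|^p<\infty\qquad\text{for all }k,p .
\end{equation}
It is a \emph{stationary state} if its law is also invariant under translations in $t$. Ergodicity of a state refers to the action of $\R^2$.

Let $m_\pm(x,t;z)$ be the Weyl functions of $L(t)$, let $g=-1/(m_++m_-)$ be the diagonal Green function, and let $\rho(x,t;dE)$ be its spectral measure. An eigenvalue $E_j$ contributes $\psi_j(x,t)^2\delta_{E_j}$ to $\rho$. Inside an expectation, omitted arguments mean $(x,t)=(0,0)$. For a stationary state and $z\in\C_+$ we set
\[
w(z)=\E\,m_+,\qquad \wh(z)=\E[(2u+4z)m_+],\qquad \gamma=-\Re w,\qquad h=\Re\wh .
\]
The \emph{density of states} is $N=\E\rho$. It determines $w$ and is determined by it. The boundary value $\gamma(E)=\gamma(E+i0)\ge0$ is the Lyapunov exponent. The part of $N$ carried by $\{\gamma=0\}$ is what soliton gas theory calls a condensate \cite{CERT}; the cnoidal waves in \cite{GGJM} are examples. Finally we define $v$ and $\iota$ by
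\begin{equation}\label{vdef}
v(E)N(dE)=\E\big[(6u-12E)\rho(dE)\big],\qquad \iota(E)N(dE)=\E\sum_j\psi_j^4\,\delta_{E_j}(dE).
\end{equation}
The first measure is the mean current of the conserved density $\rho$.

For the initial value problem, a \emph{homogeneous family} consists of admissible solutions $u_n$ that satisfy \eqref{mom} uniformly in $n$, and times $T_n\to+\infty$, such that
\begin{equation}\label{hom}
\frac1{XT_n}\int_0^{XT_n}m_+(x,0;z)\,dx\longrightarrow w(z)\quad\text{in probability},\qquad X>0,\ z\in\C_+,
\end{equation}
for a deterministic $w$. This says that the initial data have a density of states $N$. We write $\PP_n$ for the law of $u_n(\cdot,s+\cdot)$, with $s$ uniform in $[0,T_n]$. There are three main examples, checked in Appendix~\ref{app}.
\begin{itemize}
\item[(A)] $u_n=u$ is a random \emph{soliton gas} whose law is invariant and ergodic under translations in $x$. By a soliton gas we mean a locally uniform limit of multi-soliton solutions with all $\kappa_j\le\kappa_0$, for a fixed $\kappa_0$.
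\item[(B)] $q$ is any stationary ergodic random function with $|q^{(k)}|\le C_k$ for all $k$. To form $u_n(\cdot,0)$, multiply $q$ by a cutoff with bounded derivatives that is supported in $(0,\ell_n)$ and equals $1$ on $[1,\ell_n-1]$, extend periodically, and translate uniformly at random. Here $\ell_n,T_n\to\infty$ at arbitrary relative rates, so the volume may be sent to infinity first.
\item[(C)] $u_n=u$ is an ergodic stationary state.
\end{itemize}

\subsection{Statement of the results}

In Sections \ref{sec:lln}--\ref{sec:motion} we prove that \emph{every ergodic stationary state} has the following properties.
\begin{itemize}
\item[(1)] Almost surely, for all $t$, the operator $L(t)$ has pure point spectrum in $\{\gamma>0\}$ (Theorem~\ref{thm:pp}).
\item[(2)] Almost surely, every eigenfunction with $\gamma(E_j)>0$ travels with velocity $v(E_j)$ (Theorem~\ref{thm:motion}):
\begin{equation}\label{ballistic}
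\lim_{t\to+\infty}\int_{|x-v(E_j)t|\le\epsilon t}\psi_j(x,t)^2dx=1\qquad\text{for all }\epsilon>0 .
\end{equation}
\item[(3)] The functions $h$, $v$ and $\iota$ depend only on $N$. They satisfy the equation of state $h(E+i0)=v(E)\gamma(E)$ for $N$-a.e.\ $E$, and
\begin{equation}\label{pair}
\E[\rho(dE)\rho(dE')]=\frac{v(E')-v(E)}{12(E-E')}\,N(dE)N(dE')+\iota(E)N(dE)\,\delta_E(dE').
\end{equation}
On a set of full $N$-measure, $v(E)+4E$ is non-increasing and $\iota\ge\gamma/3$ (Theorems~\ref{thm:id} and \ref{thm:eos}).
\end{itemize}
For a general ergodic potential, a positive Lyapunov exponent is compatible with purely singular continuous spectrum \cite{PF}. By (1), invariance under KdV excludes this. By (3), interactions never reduce the relative velocity of two solitons.

In Section \ref{sec:limit} we treat an arbitrary homogeneous family.
\begin{itemize}
\item[(4)] The laws $\PP_n$ are tight. Every limit point is a mixture of ergodic stationary states, almost all of which have the density of states $N$ of the initial data (Theorem~\ref{thm:relax}).
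\item[(5)] The time averages of the first four moments converge (Theorem~\ref{thm:moments}). The limits are
\begin{equation}\label{four}
\begin{gathered}
\E u=-4a_1,\qquad \E u^2=\tfrac{16}3a_3,\qquad \E u^3=\tfrac83b_3-\tfrac{96}5a_5,\\
\E u^4=\tfrac{192}7a_7-\tfrac{16}5b_5-\tfrac{32}3\,(a_1b_3-4a_3^2).
\end{gathered}
\end{equation}
The coefficients depend only on $N$. With $z=-\kappa^2\to i\infty$ and $\Re\kappa>0$, they are defined by
\begin{equation}\label{ab}
w'(z)\sim\frac1{2\kappa}+\sum_{k\text{ odd}}\frac{a_k}{\kappa^{k+2}},\qquad
\wh'(z)\sim-6\kappa-\sum_{k\text{ odd}}\frac{b_k}{\kappa^{k+2}} .
\end{equation}
\end{itemize}
Thus, if $\gamma>0$ holds $N$-almost everywhere, the limit states have pure point spectrum whatever the spectral type of the initial data.

In Section \ref{sec:gas} we specialize to soliton gases. There $v$ is the unique bounded solution of \eqref{eos}, and $a_k=\int\kappa^kdf$, $b_k=\int\kappa^kv\,df$. An ergodic stationary gas with no condensate at negative energies is exactly an infinite sum \eqref{sum}.

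The main tool is the div--curl lemma of Murat and Tartar \cite{Ta}, applied to two identities. The first is an interaction Morawetz identity, in the spirit of \cite{PV}. The second is a space-time version of identities of Kotani \cite{Ko84}. The function $\xi$ below is a microscopic form of the free coordinate of generalized hydrodynamics \cite{DSY,HD}. The last step in the proof of (1) is the Ishii--Pastur argument, applied to a general reference measure as in \cite{DS}.

\section{Two Jacobian identities}\label{sec:jac}

\subsection{The Weyl functions}
Let $u$ be admissible. We write $z=E+i\eta$ with $\eta>0$, and put
\[
U=1+|z|+\sup_{|y-x|\le2}|u(y,t)| .
\]
By Sobolev's inequality $U$ has moments of all orders, uniformly in $(x,t)$. Hence $u$ grows more slowly than any power of $|x|$, and $L(t)$ is in the limit point case.

Let $\psi_\pm$ solve \eqref{lax}, with $\psi_\pm(0,0)=1$ and $\psi_\pm(\cdot,0)\in L^2(\R_\pm)$. By the ergodic theorem they decay exponentially at $t=0$, while the transfer matrix from $(x,0)$ to $(x,t)$ is $e^{o(|x|)}$. So they decay exponentially at all times, and $m_\pm=\pm\partial_x\psi_\pm/\psi_\pm$. Their Wronskian $W$ is constant, and $g=\psi_+\psi_-/W$. The Weyl matrix
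\[
M=\begin{bmatrix}g&g_x/2\\ g_x/2&-m_+m_-g\end{bmatrix}
\]
is a Herglotz function of $z$. We use three standard bounds.
\begin{itemize}
\item[(W1)] If $L\psi=z\psi$ and $J\subset[x-2,x+2]$ is an interval with $\frac12\le|J|U^{1/2}\le1$, then $\sup_J(U|\psi|^2+|\psi_x|^2)\le CU^{3/2}\int_J|\psi|^2$.
\item[(W2)] The quantities $|m_\pm|$, $1/\Im m_\pm$ and $\|M\|$ are polynomially bounded in $U$, locally uniformly in $z\in\C_+$. For $E$ in a compact set $K$ and $\eta\le\frac12$,
\[
\eta\|M(z)\|\le C\|M(i)\|,\qquad \int_K\|M(E+i\eta)\|\,dE\le C\|M(i)\|\log\frac1\eta .
\]
\item[(W3)] In each sector $\delta\le\arg z\le\pi-\delta$, the functions $m_\pm$ have their WKB expansions to all orders. The constants in the remainders are polynomially bounded in the local $C^k$ norms of $u$. In particular
\begin{equation}\label{wkb}
\partial_x\log\psi_+=iz^{1/2}+O(|z|^{-1/2}),\qquad \partial_t\log\psi_+=4iz^{3/2}+O(|z|^{-1/2}).
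\end{equation}
\end{itemize}
Indeed, (W1) follows by scaling and compactness. The same argument, applied to Weyl discs, places $U^{-1/2}m_\pm(iU)$ in a fixed compact subset of $\C_+$. The Schwarz--Pick lemma and the Herglotz representation then give (W2). The expansion (W3) is local because the Weyl disc of a unit interval is exponentially small in $|z|^{1/2}$.

The function $g(x,t;z)$ is a quadratic form in the entire solutions of \eqref{lax}, with matrix $M(0,0;z)$. Stieltjes inversion therefore gives
\begin{equation}\label{rep}
\rho(x,t;dE)=\big(\phi_1(x,t;E)^2+\phi_2(x,t;E)^2\big)\rho_0(dE),
\end{equation}
where $\rho_0$ does not depend on $(x,t)$ and $\phi_1,\phi_2$ are real solutions of \eqref{lax}, not both zero. In particular the eigenvalues are constant in time, and the normalized eigenfunctions may be taken to solve \eqref{lax}.

\subsection{The identities}
Any product $p=\psi\tilde\psi$ of two solutions of \eqref{lax} satisfies
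\begin{equation}\label{cons}
p_t=k_x,\qquad k=2p_{xx}+(12z-6u)p=(8z-2u)\psi\tilde\psi+4\psi_x\tilde\psi_x .
\end{equation}
If $(\tilde p,\tilde k)$ is another such pair, with spectral parameter $\zeta$, then
\begin{equation}\label{mor}
\tilde p\,k-p\,\tilde k=12(z-\zeta)\,p\,\tilde p+2\partial_x(\tilde p\,p_x-p\,\tilde p_x).
\end{equation}
This is the first identity. For the second, write $\{P,P'\}=P_xP'_t-P_tP'_x$ and define
\begin{equation}\label{xiH}
\xi=-\tfrac12\log\int_x^\infty|\psi_+|^2=-\log|\psi_+|-\tfrac12\log\frac{\Im m_+}\eta,\qquad H=\partial_z\log\psi_+-g\,\partial_zm_+ .
\end{equation}

\begin{lemma}\label{lem:jac}
We have
\begin{gather}
\xi_x=\frac\eta{2\Im m_+},\quad \xi_t=(8E-2u+4|m_+|^2)\xi_x,\quad H_x=g,\quad H_t=2g_{xx}+(12z-6u)g,\label{grad}\\
\{\xi,H\}=8i\eta\,\xi_xg-4\xi_x^2+\partial_x(2\xi_x+2i\eta g).\label{jac}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{lax}, $\partial_t|\psi|^2=\partial_x[(8E-2u)|\psi|^2+4|\psi_x|^2]$. This gives the derivatives of $\xi$. The function $WH$ is the Wronskian of $\partial_z\psi_+$ and $\psi_-$. Differentiating \eqref{lax} in $z$ then gives $H_x=g$ and $H_t=(8z-2u-4m_+m_-)g$, which is the stated expression by \eqref{cons}. Consequently
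\[
\{\xi,H\}=\xi_x\big[8i\eta g-4m_+(m_-+\overline{m_+})g\big].
\]
Since $(m_-+\overline{m_+})g=-1-2ig\Im m_+$ and $2m_+g=g_x-1$, this equals $8i\eta\xi_xg+4\xi_x\Re m_++2i\eta g_x$. Finally, $\xi_{xx}=2\xi_x\Re m_++2\xi_x^2$.
\end{proof}

Both $\xi$ and $\Im H$ increase in $x$. From (W1) we obtain, with absolute constants,
\begin{equation}\label{speed}
\xi_x\le CU^{1/2},\qquad|\xi_t|\le CU^{3/2},\qquad\int_x^{x+1}|\xi_t|\le CU\int_x^{x+1}\xi_x .
\end{equation}
For the last bound, note that $\xi$ varies by $O(1)$ on each interval $J$ in (W1).

In a stationary state, taking expectations in \eqref{xiH} and \eqref{grad} gives
\begin{equation}\label{means}
\E\xi_x=\gamma,\qquad\E\xi_t=-h,\qquad w'=\E g,\qquad \wh'=\E[(12z-6u)g].
\end{equation}
So Stieltjes inversion of $w'$ and $\wh'$ gives the measures $N$ and $-vN$. The even extension of $\gamma$ to $\C$ is locally bounded and subharmonic, with $\Delta\gamma=2\pi N$. It equals the mean Lyapunov exponent at every point, and $N$ has no atoms \cite{CS,PF}. By Harnack's inequality, $\gamma(z)\ge\eta/C$ on bounded sets.

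\subsection{Two auxiliary lemmas}

\begin{lemma}\label{lem:dc}
Let $P_n,P'_n$ be random smooth functions on $\R^2$ that vanish at the origin. Suppose their gradients are jointly stationary in $x$ and uniformly bounded in $L^4(\PP)$. Suppose that $T_n^{-1}P_n(T_n\cdot)$ and $T_n^{-1}P'_n(T_n\cdot)$ converge in probability, at each point of $[0,1]^2$, to deterministic linear functions $P$ and $P'$. Then
\[
\frac1{T_n}\int_0^{T_n}\E\{P_n,P_n'\}(0,t)\,dt\to\{P,P'\}.
\]
\end{lemma}

\begin{proof}
Use the same letters for the rescaled functions. They converge in $L^2(\PP\otimes dx\,dt)$. For $\varphi\in C_c^\infty((0,1)^2)$,
\[
\E\iint\varphi\{P_n,P_n'\}=-\E\iint P_n\{\varphi,P_n'\}=-\E\iint P\{\varphi,P'_n\}+o(1).
\]
One more integration by parts shows that the limit is $\iint\varphi\{P,P'\}$. Now let $\varphi\uparrow1$.
\end{proof}

The convergence hypothesis holds when the gradients are stationary functionals of an ergodic state. Indeed, the ergodic theorem gives weak convergence of the rescaled gradients, and $W^{1,4}$ embeds compactly into $C^0$.

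\begin{lemma}\label{lem:liou}
Let $s\ge0$ be smooth and subharmonic in $\C_+$ and bounded by a polynomial in $|z|$. Suppose $s\to0$ at infinity in each sector $\delta\le\arg z\le\pi-\delta$. If the even extension of $s$ is subharmonic in the sense of distributions, then $s=0$. This is the case if $\int_K(\partial_\eta s)_-\,dE\to0$ as $\eta\to0$ for every compact $K$.
\end{lemma}

\begin{proof}
By the Phragm\'en--Lindel\"of principle in thin sectors around $\R_\pm$, the extension is bounded. A bounded subharmonic function on $\C$ is constant, so $s=0$. For the last claim, Green's formula gives
\[
\iint_{\Im z>\eta}s\,\Delta\varphi\ge\int(\varphi\,\partial_\eta s-s\,\partial_\eta\varphi)(E+i\eta)\,dE\ge-o(1)
\]
for every test function $\varphi\ge0$ that is even in $\Im z$.
\end{proof}

\section{Behaviour of the Weyl solutions as $t\to+\infty$}\label{sec:lln}

The imaginary part of \eqref{jac} carries a factor $\eta$. Near the real axis, $\Im H$ is therefore almost constant along the level lines of $\xi$. We use this to determine the growth of $\psi_+$ in time from its initial growth in space.

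\begin{prop}\label{prop:lln}
For a homogeneous family, $\alpha_n(z)=-T_n^{-1}\log|\psi_+(0,T_n;z)|$ converges in probability, locally uniformly in $\C_+$. The limit is deterministic and depends only on $w$.
\end{prop}

\begin{proof}
The $\alpha_n$ are harmonic. By (W2) they are bounded in every $L^p(\PP)$, locally uniformly in $z$, so their laws are tight. Take two subsequences that converge in law, possibly from two families with the same $w$. Realize them independently and mark the second with a prime. It suffices to prove that
\[
s=\lim\E(\alpha_n-\alpha'_n)^2
\]
vanishes. This function is smooth and subharmonic. It is $O((1+|z|)^3)$ by \eqref{speed}, and it tends to zero in sectors by \eqref{wkb}. We verify the last condition of Lemma~\ref{lem:liou}.

Fix $z$ with $E\in K$ and $\eta\le\frac12$. We drop the index $n$, and $o(1)$ denotes convergence to zero in probability. Subtract constants so that $\xi(0,0)=H(0,0)=0$. By \eqref{hom}, \eqref{xiH}, (W2) and Cauchy's estimates,
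\begin{equation}\label{init}
\begin{aligned}
\xi(XT,0)&=T(\gamma X+o(1)),&\Im H(XT,0)&=T(\gamma_\eta X+o(1)),\\
\xi(0,T)&=T(\alpha+o(1)),&\Im H(0,T)&=T(\alpha_\eta+o(1)).
\end{aligned}
\end{equation}
By monotonicity, the first line holds locally uniformly in $X\in\R$.

\emph{Step 1: the level lines stay in a box.} Let $c=\eta^{-1/4}$ and $\bar\xi=\int_x^{x+1}\xi$. By \eqref{speed},
\[
c\,\bar\xi_x\pm\bar\xi_t\ge-CU^{3/2}\mathbf 1_{\{CU>c\}} .
\]
The right side has mean $O(\eta^p)$ for every $p$, while $\gamma\ge\eta/C$. Integrate along the four segments $x=\pm c(T-t)$ and $x=\pm c(5T+t)$, $0\le t\le T$, and use Markov's inequality. Outside an event of probability $O(\eta^4)+o(1)$ we obtain
\begin{equation}\label{box}
|\alpha|,\ |\xi(0,T)|/T\le2c\gamma,\qquad\{|\xi|\le4c\gamma T,\ 0\le t\le T\}\subset\{|x|\le7cT\}.
\end{equation}

\emph{Step 2: an area estimate.} Write $\Im H(x,t)=\Theta(\xi(x,t),t)$. Then $\Theta(y,t)$ increases in $y$, and $\xi_x\Theta_t=\Im\{\xi,H\}$. When \eqref{box} holds,
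\[
\frac1{T^2}\int_{|y|\le4c\gamma T}|\Theta(y,T)-\Theta(y,0)|\,dy\le\varepsilon:=\frac1{T^2}\int_0^T\!\!\int_{|x|\le7cT}|\Im\{\xi,H\}|\,dx\,dt .
\]
Put $\beta=\gamma_\eta/\gamma\ge0$, $D=\alpha_\eta-\beta\alpha$ and $y_0=\xi(0,T)$. By \eqref{init}, $\Theta(y,0)=\beta y+o(T)$. Since $\Theta(\cdot,T)$ increases,
\[
\Theta(y,T)-\Theta(y,0)\ge TD-\beta(y-y_0)+o(T)\qquad\text{for }y\ge y_0,
\]
and the reverse inequality holds for $y\le y_0$. Integrate over $[y_0,y_0+\sigma T]$ if $D\ge0$, and over $[y_0-\sigma T,y_0]$ otherwise. This gives
\begin{equation}\label{area}
\sigma|D|-\tfrac12\beta\sigma^2\le\varepsilon+o(1),\qquad\text{uniformly for }0\le\sigma\le2c\gamma .
\end{equation}

\emph{Step 3: comparison.} Let $d=\alpha-\alpha'$, and apply \eqref{area} to both sequences with $\sigma=|d|/2$. Then
\[
d\,d_\eta=\beta d^2+d(D-D')\ge4\beta\sigma^2-2\sigma(|D|+|D'|)\ge-2(\varepsilon+\varepsilon')+o(1).
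\]
For large $n$ we have $\|d\,d_\eta\|_{L^2(\PP)}\le C/\eta$, by \eqref{speed} and Cauchy's estimates. So the exceptional event contributes $O(\eta)$ to the mean, and
\[
(\partial_\eta s)_-\le4\liminf_n\E(\varepsilon+\varepsilon')+C\eta .
\]
By \eqref{jac}, $|\Im\{\xi,H\}|\le C\eta U^{1/2}\|M\|$. Hence (W2) and Fatou's lemma give $\int_K(\partial_\eta s)_-dE\le Cc\,\eta\log(1/\eta)$, which tends to zero.
\end{proof}

\begin{theorem}\label{thm:id}
For a homogeneous family the laws $\PP_n$ are tight in $C^\infty(\R^2)$. Every limit point is a stationary state with $\E m_+=w$, and its function $\wh$ depends only on $w$. For $z\in\C_+$ and $\zeta\in\C\setminus\R$ it satisfies
\begin{align}
12(z-\zeta)\,\E[g(z)g(\zeta)]&=\wh'(z)w'(\zeta)-w'(z)\wh'(\zeta),\label{F1}\\
\E[8i\eta\,\xi_xg-4\xi_x^2]&=\gamma\,\wh'+h\,w',\label{F2}
\end{align}
where analytic functions are extended to $\C_-$ by conjugation. In particular all this holds for every ergodic stationary state.
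\end{theorem}

\begin{proof}
Tightness follows from \eqref{mom} and \eqref{kdv}, and limits of time averages are invariant in time. The Weyl functions are continuous under locally uniform convergence to a limit point potential. By (W2), their moments pass to the limit.

Apply Proposition~\ref{prop:lln} with $ST_n$ in place of $T_n$, and use \eqref{hom} and invariance in $x$. We find that $T_n^{-1}\log|\psi_+(XT_n,ST_n;z)|$ converges in probability to a deterministic linear function of $(X,S)$ that depends only on $w$. Taking expectations identifies its coefficients with $\Re\E m_+$ and $\Re\wh$ in the limit state. By \eqref{wkb}, the real parts determine these two analytic functions.

By \eqref{xiH}, the rescaled $\xi$ and $H$ then converge to $\gamma X-hS$ and $w'X+\wh'S$. Apply Lemma~\ref{lem:dc} to the pairs $(H(\zeta),H(z))$ and $(\xi,H)$, using \eqref{mor} and \eqref{jac}. The $x$-derivatives there have mean zero.
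\end{proof}

\section{The equation of state and pure point spectrum}\label{sec:pp}

\subsection{Boundary values on the real axis}
Put $Q(E,E')=\dfrac{v(E')-v(E)}{12(E-E')}$. The next theorem does not assume ergodicity.

\begin{theorem}\label{thm:eos}
Let a stationary state satisfy \eqref{F1} and \eqref{F2}. Then \eqref{pair} holds. There is a set of full $N$-measure on which $h(E+i0)=v(E)\gamma(E)$, $Q\ge\frac13$, $\iota\ge\gamma/3$, and
\begin{equation}\label{Rlim}
R(E+i\eta):=\E[4\xi_x^2+8\eta\,\xi_x\Im g]\longrightarrow12\gamma(E)\iota(E)\qquad\text{as }\eta\to0 .
\end{equation}
This set is a countable union of compact sets $B$, called good, with the following properties. The functions $\gamma$ and $\iota$ are continuous on $B$, the convergence $\gamma(E+i\eta)\to\gamma(E)$ is uniform on $B$, and
\begin{equation}\label{diag}
\gamma(E+i|E-E'|)\,Q(E,E')-\iota(E')\to0\quad\text{uniformly as }|E-E'|\to0,\quad E\ne E'\in B .
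\end{equation}
\end{theorem}

Where $\gamma>0$, \eqref{diag} says that $\iota=\gamma|v'|/12$, with the derivative taken along $B$.

\begin{proof}
Disintegrate $\rho(dE)\PP(du)=N(dE)\PP_E(du)$, and let $G_E(z)=\int g(z)\,d\PP_E$. For $N$-a.e.\ $E$ this is a Herglotz function whose measure has mass $\iota(E)$ at $E$. Stieltjes inversion of \eqref{F1} in $\zeta$ gives
\begin{equation}\label{palm}
F_E'(z)=12(z-E)G_E(z),\qquad\text{where }F_E=\wh+v(E)w .
\end{equation}
A second inversion, in $z$, gives \eqref{pair} off the diagonal. On the diagonal, \eqref{pair} is the definition of $\iota$.

By \eqref{palm}, $F_E'(z)\to-12\iota(E)$ as $z\to E$ in the cone $|\Re z-E|\le\Im z$. Hence $\Re F_E=h-v(E)\gamma$ has a limit in this cone. We claim that the limit is zero. At $z=E+i\eta$, the imaginary part of \eqref{F2} reads
\[
(h-v(E)\gamma)\Im w'=8\eta\,\E[\xi_x\Re g]-\gamma\Im F_E' .
\]
Every Herglotz function satisfies $\eta\Re g(E+i\eta)\to0$. So the right side tends to zero, by (W2), \eqref{speed} and dominated convergence. Also $\Im w'\ge N([E-\eta,E+\eta])/2\eta$, which stays away from zero for $N$-a.e.\ $E$. This proves the claim. Integrating $F'_E$, we get in the cone
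\begin{equation}\label{cone}
h(z)-v(E)\gamma(z)=-12\iota(E)(\Re z-E)+o(\Im z).
\end{equation}

The real part of \eqref{F2} gives
\[
4\gamma^2\le R=-\gamma^2\,\partial_E(h/\gamma)=-\gamma\Re F_E'-(h-v(E)\gamma)\Re w' .
\]
So $h/\gamma+4E$ is non-increasing on each horizontal line. By \eqref{cone} and $\gamma\ge\eta/C$, we have $(h/\gamma)(E+i\eta)\to v(E)$. Hence $Q\ge\frac13$. Since $w'=O(1/\eta)$, the last expression for $R$ gives \eqref{Rlim}, and then $\iota\ge\gamma/3$.

The theorems of Egorov and Lusin provide compact sets $B$ with the stated continuity properties, on which \eqref{cone} is uniform. Evaluate \eqref{cone} for $E$ and for $E'$ at $z=E+i|E-E'|$ and subtract. The result is \eqref{diag}.
\end{proof}

\subsection{Absence of continuous spectrum}
We call a good set \emph{regular} if $\gamma>0$ on it. Countably many regular sets cover $\{\gamma>0\}$ up to an $N$-null set. By \eqref{diag} and the monotonicity of $v$, the kernel $Q$ is bounded on $B\times B$ when $B$ is regular.

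\begin{lemma}\label{lem:ac}
If a random measure $\nu$ on a compact set $B$ satisfies $\E[\nu\otimes\nu]\le C\,N\otimes N$, then $\nu\ll N$ almost surely.
\end{lemma}

\begin{proof}
Let $I$ run over the intersections with $B$ of the dyadic intervals of length $2^{-k}$. The sums $\sum_I\nu(I)^2/N(I)$ increase with $k$ and have mean at most $CN(B)$, so they are almost surely bounded. The martingale $\sum_I\mathbf 1_I\,\nu(I)/N(I)$ then converges in $L^2(N)$, and its limit is a density for $\nu$.
\end{proof}

\begin{theorem}\label{thm:pp}
In an ergodic stationary state, almost surely, $L(t)$ has pure point spectrum in $\{\gamma>0\}$ for all $t$.
\end{theorem}

\begin{proof}
Let $B$ be regular and let $\nu$ be the continuous part of $\rho(0,0;\cdot)$ on $B$. The measure $\nu\otimes\nu$ does not charge the diagonal. By \eqref{pair}, $\E[\nu\otimes\nu]\le C\,N\otimes N$. Hence $\nu\ll N$ almost surely.

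For fixed $E$, the growth rates as $x\to\pm\infty$ of the transfer matrix of $L(t)$ exist almost surely and coincide. They do not depend on $t$, because the transfer matrices in time are $e^{o(|x|)}$. By ergodicity they equal $\gamma(E)$. The theorems of Oseledets and Fubini now give the following, almost surely, for $N$-a.e.\ $E\in B$: either $E$ is an eigenvalue, or every non-zero solution grows exponentially in at least one direction. Since $\nu\ll N$ and $\nu$ has no atoms, the second alternative holds for $\nu$-a.e.\ $E$.

On the other hand, $\int\rho(x,0;B)(1+x^2)^{-1}dx$ has finite mean. By \eqref{rep}, for $\nu$-a.e.\ $E$ there is a non-zero solution with $\int\phi^2(1+x^2)^{-1}dx<\infty$. By (W1) it cannot grow exponentially. Thus $\nu=0$.

By stationarity the same holds at all rational $x$. Then \eqref{rep} shows that $\rho_0$, and with it every $\rho(x,t;\cdot)$, is atomic on $\{\gamma>0\}$.
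\end{proof}

\section{Motion of the individual solitons}\label{sec:motion}

So far $v(E)$ is only an average velocity. We now show that each soliton attains it.

\begin{theorem}\label{thm:motion}
In an ergodic stationary state, almost surely, \eqref{ballistic} holds for every eigenvalue with $\gamma(E_j)>0$.
\end{theorem}

\begin{proof}
Fix a bounded Borel set $K\subset\{\gamma>0\}$. All sums below run over $E_j\in K$. Define a finite measure on pairs $(u,E_j)$ by
\[
\QQ[F]=\E\sum_j\psi_j(0,0)^2F(u,E_j).
\]
If $\varphi_j(x)\ge0$ is covariant under translations in $x$, then stationarity gives
\begin{equation}\label{mt}
\QQ\Big[\int\varphi_j\,dx\Big]=\E\sum_j\varphi_j(0).
\end{equation}
Let $k_j$ be the function $k$ of \eqref{cons} for $p=\psi_j^2$, and let $P_j(x,t)=\int_{-\infty}^x\psi_j^2$. By \eqref{mt} and (W2), $\int_0^1\!\int|k_j|\,dx\,dt\in L^1(\QQ)$. So there is no flux from infinity, and $\partial_tP_j=k_j$.

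For $0<a<1$ define the quantile $X_j(t,a)$ by $P_j(X_j,t)=a$. Let $Y_t$ be the position at time $t$ of the quantile that starts at $x=0$. The flow
\[
\mathsf S_t(u,E_j)=\big(u(Y_t+\cdot,t+\cdot),E_j\big)
\]
preserves $\QQ$. To see this, use stationarity in $x$ to write
\[
\QQ[F\circ\mathsf S_t]=\E\sum_j\int_0^1\mathbf 1_{\{X_j(0,a)\in[0,1)\}}F\big(u(X_j(t,a)+\cdot,t+\cdot),E_j\big)\,da .
\]
Split the integral according to the integer part $l$ of $X_j(t,a)$, translate $u$ by $(l,t)$, and sum over $l$. The result is $\QQ[F]$.

The function $Y_t$ is an additive cocycle over $\mathsf S_t$. Computing the area between the graphs of $\min_tP_j$ and $\max_tP_j$ in two ways gives
\[
\int_0^1\sup_{0\le t\le1}|X_j(t,a)-X_j(0,a)|\,da\le\int_0^1\!\!\int|k_j|\,dx\,dt .
\]
So $\sup_{t\le1}|Y_t|\in L^1(\QQ)$, by \eqref{mt}. By Birkhoff's theorem $Y_t/t$ converges $\QQ$-a.e., and hence $X_j(t,a)/t$ converges for a.e.\ $a$. The difference $X_j(t,a)-Y_t=X_j(0,a)\circ\mathsf S_t$ has a law independent of $t$. Therefore the limit is a number $c_j$ that does not depend on $a$. It remains to prove that $c_j=v(E_j)$.

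For bounded Borel $F$ put $p_F=\sum F(E_j,c_j)\psi_j^2$ and $k_F=\sum F(E_j,c_j)k_j$. By \eqref{rep} and (W2), these are smooth stationary fields with finite moments, and $\partial_tp_F=\partial_xk_F$. The function $F(E_j,c_j)$ is invariant under $\mathsf S_t$, and
\[
\int_0^1\big(X_j(1,a)-X_j(0,a)\big)da=-\int_0^1\!\!\int k_j\,dx\,dt .
\]
Hence $-\E k_F=\QQ[FY_1]=\QQ[Fc_j]$.

Let $\widetilde N$ be the law of $(E_j,c_j)$ under $\QQ$. Apply Lemma~\ref{lem:dc} and \eqref{mor} to the functions with gradients $(p_F,k_F)$ and $(p_{F'},k_{F'})$. We obtain
\[
(c'-c)\,\widetilde N(dE,dc)\,\widetilde N(dE',dc')=12(E-E')\,\E\sum_{j,l}\psi_j^2\psi_l^2\,\delta_{(E_j,c_j)}\otimes\delta_{(E_l,c_l)} .
\]
So $(E-E')(c'-c)\ge0$ for any two points in the support of $\widetilde N$. Such a set is a graph except over countably many $E$. Since $N$ has no atoms, $c_j$ is a deterministic function of $E_j$. Take $F$ to depend on $E$ alone. Then $\QQ[Fc_j]=-\E k_F=\int_KFv\,dN$, by \eqref{vdef} and Theorem~\ref{thm:pp}. So this function is $v$.
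\end{proof}

\section{Behaviour of the potential $u(x,t)$ as $t\to+\infty$}\label{sec:limit}

\subsection{The density of states of the limit}
Conservation laws fix only the mean density of states of a limit point. They do not prevent the solution from separating into large regions with different densities. The next theorem excludes this.

\begin{theorem}\label{thm:relax}
Let $\PP$ be a limit point of $\PP_n$ for a homogeneous family, with ergodic components $\PP^\theta$. Then $N^\theta=N$ for almost every $\theta$.
\end{theorem}

\begin{proof}
Theorem~\ref{thm:eos} applies to $\PP$ and to almost every $\PP^\theta$. Write $\langle\cdot\rangle$ for the average over $\theta$. Then $N=\langle N^\theta\rangle$, $\gamma=\langle\gamma^\theta\rangle$ and $R=\langle R^\theta\rangle$. By \eqref{pair},
\begin{equation}\label{mix}
\langle Q^\theta\,N^\theta\otimes N^\theta\rangle=Q\,N\otimes N,\qquad\langle\iota^\theta N^\theta\rangle=\iota N .
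\end{equation}
Let $B$ be regular for $\PP$. Since $Q^\theta\ge\frac13$, Lemma~\ref{lem:ac} gives $N^\theta=r^\theta N$ on $B$. Put $s^\theta=\gamma^\theta/\gamma$ and $q=\iota/\gamma$. Where $r^\theta>0$, put $q^\theta=\iota^\theta/\gamma^\theta\in[\frac13,\infty]$, with the convention $0/0=\frac13$. Elsewhere put $q^\theta=0$. We claim that for $N$-a.e.\ $E\in B$
\begin{equation}\label{three}
\langle q^\theta(r^\theta)^2\rangle\le q,\qquad\langle q^\theta r^\theta s^\theta\rangle=q,\qquad\langle q^\theta(s^\theta)^2\rangle\le q .
\end{equation}

Let $I_k$ be the intersection with $B$ of the dyadic interval of length $2^{-k}$ that contains $E$. Set
\[
A_k^\theta=N(I_k)^{-2}\iint_{I_k\times I_k}Q^\theta\,dN^\theta dN^\theta .
\]
By \eqref{mix} and \eqref{diag}, $\langle A_k^\theta\rangle\to q(E)$. Almost every $E$ with $r^\theta(E)>0$ lies in a good set $B'$ for $\PP^\theta$ and satisfies $N^\theta(I_k\cap B')/N(I_k)\to r^\theta(E)$. By \eqref{diag} and $Q^\theta\ge\frac13$, the lower limit of $Q^\theta$ at $(E,E)$ along $B'\times B'$ is at least $q^\theta(E)$. So $\liminf A_k^\theta\ge q^\theta(r^\theta)^2$, and Fatou's lemma gives the first relation in \eqref{three}.

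In particular $q^\theta<\infty$, so $\iota^\theta=q^\theta\gamma^\theta$ where $r^\theta>0$. The second relation now follows from \eqref{mix}. The third follows from $R=\langle R^\theta\rangle$, \eqref{Rlim} and Fatou's lemma, since $R^\theta\ge0$.

By \eqref{three}, $\langle q^\theta(r^\theta-s^\theta)^2\rangle\le0$. So $r^\theta=s^\theta$ where $r^\theta>0$. Both have average $1$, so they agree almost everywhere. Thus $N^\theta=(\gamma^\theta/\gamma)N$ on $\{\gamma>0\}$.

Let $d=\gamma^\theta-\gamma$. The measure $d\cdot(N^\theta-N)$ equals $(d^2/\gamma)N$ on $\{\gamma>0\}$. On $\{\gamma=0\}$ we have $\gamma^\theta=0$ $N$-a.e., so there it equals $\gamma^\theta N^\theta$. Hence $d\,\Delta d\ge0$. As $d$ is a difference of locally bounded subharmonic functions, radial mollification gives $\Delta(d^2)\ge2d\,\Delta d\ge0$. Lemma~\ref{lem:liou} applies to $d^2$, by \eqref{wkb} and \eqref{speed}. So $d=0$ and $N^\theta=N$.
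\end{proof}

\subsection{The first four moments}

\begin{theorem}\label{thm:moments}
For a homogeneous family and $p=1,2,3,4$, the averages $T_n^{-1}\int_0^{T_n}\E u_n(0,t)^pdt$ converge to the values \eqref{four}.
\end{theorem}

\begin{proof}
By \eqref{mom} and Theorem~\ref{thm:id}, it suffices to prove \eqref{four} in each limit state. We have $g\sim\frac1{2\kappa}+\sum_{k\text{ odd}}g_k\kappa^{-k-2}$. The coefficients obey $4g_{k+2}'=g_k'''-4ug_k'-2u'g_k$, where primes on $g_k$ and $u$ denote $x$-derivatives. In particular
\[
g_1=-\tfrac14u,\qquad g_3=\tfrac1{16}(3u^2-u''),\qquad g_5=-\tfrac1{64}(10u^3-10uu''-5u'^2+u'''').
\]
By (W3) and \eqref{means}, $a_k=\E g_k$ and $b_k=\E[6ug_k+12g_{k+2}]$. Total derivatives have mean zero. So $a_1=-\frac14\E u$, $a_3=\frac3{16}\E u^2$, $b_1=4a_3$, and
\begin{align*}
a_5&=-\tfrac5{64}\E[2u^3+u'^2],&a_7&=\tfrac7{256}\E[5u^4+10uu'^2+u''^2],\\
b_3&=-\tfrac3{16}\E[4u^3+3u'^2],&b_5&=\tfrac{15}{64}\E[3u^4+8uu'^2+u''^2].
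\end{align*}
One more relation is needed for $\E u^4$. Put $\zeta=-\mu^2$ in \eqref{F1} and compare the coefficients of $\kappa^{-3}\mu^{-5}$:
\[
a_1b_3-a_3b_1=12\,\E[g_1g_5-g_3^2]=\tfrac3{64}\E[u^4+3uu'^2].
\]
Solving these linear equations gives \eqref{four}.
\end{proof}

\section{The case of a soliton gas}\label{sec:gas}

Let $f$ be the image of $N|_{(-\infty,0)}$ under $\kappa=\sqrt{-E}$. We regard $v$ and $\gamma$ as functions of $\kappa$, and write
\[
\mathcal Gf(\kappa)=\int\log\Big|\frac{\kappa+\mu}{\kappa-\mu}\Big|f(d\mu).
\]

\begin{theorem}\label{thm:gas}
Let an ergodic stationary state be carried by soliton gases. Then $\gamma=\kappa-\mathcal Gf$, and $v$ is the unique solution of \eqref{eos} in $L^\infty(f)$. The coefficients in \eqref{four} are $a_k=\int\kappa^kdf$ and $b_k=\int\kappa^kv\,df$. If $\mathcal Gf<\kappa$ holds $f$-a.e., then almost surely $u$ is given on all of $\R^2$ by \eqref{sum}, and the $j$-th term travels with velocity $v(\kappa_j)$.
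\end{theorem}

\begin{proof}
Let $z=-\kappa^2$ and $\mu=\sqrt{-E}$. For a multi-soliton, $\kappa g$ is a rational function of $z$, and
\begin{equation}\label{refl}
g=\frac1{2\kappa}+\frac1\kappa\int_{E<0}\frac{\mu\,\rho(dE)}{\kappa^2-\mu^2},\qquad u=-4\int_{E<0}\mu\,\rho(dE).
\end{equation}
The integrands vanish at $E=0$, so both formulas persist under vague convergence of $\rho$. They therefore hold for every soliton gas. Substituting in \eqref{means}, we get
\[
w'=\frac1{2\kappa}+\frac1\kappa\int\frac{\mu\,f(d\mu)}{\kappa^2-\mu^2},\qquad
\wh'=-6\kappa-\frac1\kappa\int\frac{\mu\,v(\mu)f(d\mu)}{\kappa^2-\mu^2}.
\]
This gives $a_k$ and $b_k$. Integrating, with the constants fixed by \eqref{wkb}, gives $\gamma=\kappa-\mathcal Gf$ and $h=4\kappa^3-\mathcal G(vf)$ for $\kappa>0$. The passage to real $\kappa$ is justified because $\gamma\ge0$ makes $\mathcal Gf$ finite, and $v$ is bounded by \eqref{vdef}. The equation $h=v\gamma$ is now \eqref{eos}.

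If $\delta$ is the difference of two bounded solutions, then $\mathcal G(\delta f)=-\gamma\delta$. So the Green energy of $\delta f$ equals $-\int\gamma\delta^2df\le0$. The Green kernel of the half-plane is strictly positive definite on signed measures of finite energy, so $\delta f=0$.

The last statement follows from \eqref{refl} and Theorems~\ref{thm:pp} and \ref{thm:motion}.
\end{proof}

Soliton gases form a closed set. By Theorem~\ref{thm:relax}, Theorem~\ref{thm:gas} therefore describes the limit states in example (A), with $f$ computed from the initial data.

\section{Conclusions}

Outside the condensate, a stationary state of the KdV equation consists of solitons, and they move as the kinetic theory predicts. Ergodic initial data relax to such states in time average. The velocities, the pair correlation \eqref{pair} and the first four moments are then fixed by the initial density of states.

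Several questions are left open. We have not shown that the whole law of the limit is unique, nor removed the time average. We prove that the eigenfunctions are square integrable, but not that they decay exponentially. We do not determine the spectral type on $\{\gamma=0\}$. Rough states such as white noise are excluded by \eqref{mom}.

\appendix
\section{The three examples are homogeneous families}\label{app}

In (A), every derivative of a soliton gas is bounded by a constant that depends only on its order and on $\kappa_0$ \cite{Ma}. Condition \eqref{hom} is Birkhoff's theorem.

In (C), the spatial average of $m_+(\cdot,t;z)$ exists almost surely. It does not depend on $t$, because $\log\psi_+(x,t)-\log\psi_+(x,0)$ is stationary in $x$. By ergodicity it is constant.

In (B), the data converge in law to $q$. So $\E|A^{-1}\int_0^Am_+dx-w|$ is small for a large fixed $A$ and all large $n$. By stationarity the same holds on much longer intervals, which gives \eqref{hom}. The bound \eqref{mom} is the next lemma. Its proof follows Kotani \cite{Ko84,Ko21} in estimating a reflection coefficient just above the real axis.

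\begin{lemma}
Let $u$ be a smooth solution of \eqref{kdv}, periodic in $x$, with $|\partial_x^ju(\cdot,0)|\le C_j$ for all $j$. Then the mean of $|\partial_x^ku(\cdot,t)|^p$ over a period is bounded independently of $t$ and of the period.
\end{lemma}

\begin{proof}
Here $\E$ denotes the mean over a period at time $t$. After a Galilean transformation we may assume $u(\cdot,0)\ge0$. The function $w$ is conserved, and $L(t)\ge0$.

The function $\gamma(k^2)-\Im k$ is the Poisson integral, in $k$, of its non-negative boundary values. Comparing with (W3) at $t=0$ gives the classical sum rules, which imply $\int_0^\infty E^n\gamma(E)dE\le C_n$ for all $n$. Also $\gamma(E)\le C(1+|E|)^{1/2}$ on $\R$, and the Poisson formula in $z$ gives
\[
\frac\gamma\eta-\partial_\eta\gamma=\frac2\pi\int\frac{\eta^2\gamma(y)\,dy}{((y-E)^2+\eta^2)^2}.
\]
Let $\lambda\ge1$ and $\eta=\lambda^{-n}$. Splitting the integral at $y=\lambda/4$ shows that the left side has integral $O(\lambda^{-2n})$ over $E\in[\lambda/2,2\lambda]$.

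Put $r=|m_++\overline{m_-}|/|m_++m_-|$. Since $\E[1/\Im m_\pm]=2\gamma/\eta$,
\[
\E\Big[\Big(\frac1{\Im m_+}+\frac1{\Im m_-}\Big)r^2\Big]=\E\Big[\frac1{\Im m_+}+\frac1{\Im m_-}-4\Im g\Big]=4\Big(\frac\gamma\eta-\partial_\eta\gamma\Big).
\]
As $w$ is a Herglotz function, $\int_{\lambda/2}^{2\lambda}\E\Im m_+\,dE\le C\lambda^2$. The Cauchy--Schwarz inequality then gives $\int_{\lambda/2}^{2\lambda}\E\,r\,dE\le C_n\lambda^{1-n}$.

The harmonic function $\omega=1-\frac2\pi\arg g$ satisfies $|\omega|\le|\cos\arg g|\le r\le1$. For smooth periodic potentials with $L\ge0$, the trace formulas \cite{GS,GHSZ} state that
\[
\int_0^\infty E^j\omega(E+i0)\,dE=(-4)^{-j}\partial_x^{2j}u+\mathcal P_j,
\]
where $\mathcal P_0=0$ and $\mathcal P_j$ is a universal polynomial in $u,\dots,\partial_x^{2j-2}u$.

Split the integral by a smooth dyadic partition of unity. The piece near $E=0$ is bounded. The piece $A_\lambda$ at scale $\lambda$ satisfies $|A_\lambda|\le C\lambda^{j+1}$. Replacing $\omega(E+i0)$ by $\omega(E+i\eta)$ amounts to convolving the test function with the Poisson kernel. This changes $A_\lambda$ by at most
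\[
C\lambda^j\int\frac{\eta\min(|y|,\lambda)}{y^2+\eta^2}\,dy\le C\lambda^j(\eta\lambda)^{1/2}.
\]
Since $n$ is arbitrary, $\E|A_\lambda|$ decays faster than any power of $\lambda$, and hence so does $\E|A_\lambda|^p$. Each trace integral is therefore bounded in every $L^p$. Induction on $j$, with interpolation for the odd derivatives, completes the proof.
\end{proof}

\begin{thebibliography}{GGJMM23}

\bibitem[Agg25]{A} A. Aggarwal, Effective velocities in the Toda lattice, arXiv:2503.11407.

\bibitem[AN26]{AN} A. Aggarwal and M. Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.

\bibitem[BCSR26]{BCSR} T. Bonnemain, F. Copie, P. Suret and S. Randoux, Exact charge, current, and velocity fields of interacting Korteweg--de Vries solitons, arXiv:2606.02043.

\bibitem[BDE22]{BDE} T. Bonnemain, B. Doyon and G. El, Generalized hydrodynamics of the KdV soliton gas, J. Phys. A 55 (2022).

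\bibitem[CERT22]{CERT} T. Congy, G. El, G. Roberti and A. Tovbis, Dispersive hydrodynamics of soliton condensates for the Korteweg--de Vries equation, arXiv:2208.04472.

\bibitem[CER+24]{CE} T. Congy, G. El, G. Roberti, A. Tovbis, S. Randoux and P. Suret, Statistics of extreme events in integrable turbulence, Phys. Rev. Lett. 132 (2024).

\bibitem[CS83]{CS} W. Craig and B. Simon, Subharmonicity of the Lyaponov index, Duke Math. J. 50 (1983).

\bibitem[DS83]{DS} P. Deift and B. Simon, Almost periodic Schr\"odinger operators III, Comm. Math. Phys. 90 (1983).

\bibitem[Doy26]{Do} B. Doyon, Where solitons are in a KdV soliton gas, arXiv:2605.18093.

\bibitem[DSY18]{DSY} B. Doyon, H. Spohn and T. Yoshimura, A geometric viewpoint on generalized hydrodynamics, Nuclear Phys. B 926 (2018).

\bibitem[DP14]{DP} D. Dutykh and E. Pelinovsky, Numerical simulation of a solitonic gas in KdV and KdV--BBM equations, Phys. Lett. A 378 (2014).

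\bibitem[DZZ16]{DZZ} S. Dyachenko, D. Zakharov and V. Zakharov, Primitive potentials and bounded solutions of the KdV equation, Physica D 333 (2016).

\bibitem[El03]{El03} G. El, The thermodynamic limit of the Whitham equations, Phys. Lett. A 311 (2003).

\bibitem[El16]{El16} G. El, Critical density of a soliton gas, Chaos 26 (2016).

\bibitem[GHSZ95]{GHSZ} F. Gesztesy, H. Holden, B. Simon and Z. Zhao, Higher order trace relations for Schr\"odinger operators, Rev. Math. Phys. 7 (1995).

\bibitem[GS96]{GS} F. Gesztesy and B. Simon, The xi function, Acta Math. 176 (1996).

\bibitem[GGJM21]{GGJM} M. Girotti, T. Grava, R. Jenkins and K. McLaughlin, Rigorous asymptotics of a KdV soliton gas, Comm. Math. Phys. 384 (2021).

\bibitem[GGJMM23]{GGJMM} M. Girotti, T. Grava, R. Jenkins, K. McLaughlin and A. Minakov, Soliton versus the gas: Fredholm determinants, analysis, and the rapid oscillations behind the kinetic equation, Comm. Pure Appl. Math. 76 (2023).

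\bibitem[HD24]{HD} F. H\"ubner and B. Doyon, Existence and uniqueness of solutions to the generalized hydrodynamics equation, arXiv:2411.04922.

\bibitem[KMV20]{KMV} R. Killip, J. Murphy and M. Vi\c{s}an, Invariance of white noise for KdV on the line, Invent. Math. 222 (2020).

\bibitem[Kot84]{Ko84} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in Stochastic Analysis, North-Holland, 1984.

\bibitem[Kot21]{Ko21} S. Kotani, Construction of KdV flow: a unified approach, arXiv:2107.05428.

\bibitem[KT21]{KT} A. Kuijlaars and A. Tovbis, On minimal energy solutions to certain classes of integral equations related to soliton gases for integrable systems, arXiv:2101.03964.

\bibitem[Mar91]{Ma} V. Marchenko, The Cauchy problem for the KdV equation with non-decreasing initial data, in What is Integrability?, Springer, 1991.

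\bibitem[PF92]{PF} L. Pastur and A. Figotin, Spectra of Random and Almost-Periodic Operators, Springer, 1992.

\bibitem[PV09]{PV} F. Planchon and L. Vega, Bilinear virial identities and applications, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[Tar79]{Ta} L. Tartar, Compensated compactness and applications to partial differential equations, in Nonlinear Analysis and Mechanics: Heriot--Watt Symposium IV, Pitman, 1979.

\bibitem[Zak71]{Z71} V. Zakharov, Kinetic equation for solitons, Sov. Phys. JETP 33 (1971).

\bibitem[Zak09]{Z09} V. Zakharov, Turbulence in integrable systems, Stud. Appl. Math. 122 (2009).

\end{thebibliography}
\end{document}
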